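\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{The random Schr\"odinger equation: KPZ statistics of the high frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Schr\"odinger equation on the circle with low frequency initial data and a white in time Gaussian potential of fixed strength. The mean intensities of the Fourier modes solve a kinetic equation with a diffusivity $D$. We find where this equation stops describing a single realization, and what replaces it. At a large time $t$, the $n$-th mode is complex Gaussian with the kinetic variance if $n\ll t^{3/4}$. For $n\sim t^{3/4}$ its variance is random and is given by the KPZ equation. In a polynomial window beyond $t^{3/4}$, the logarithm of the intensity has Tracy--Widom fluctuations and converges to the Airy$_2$ process. For all $t^{3/4}\ll n\le t^{1-\eps}$, the typical intensity is the kinetic one times $\exp\{-(1+o(1))n^4/(24D^3t^3)\}$. The potential may be driven by as few as two Brownian motions.
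\end{abstract}

\section{Introduction}

This paper is about the Schr\"odinger equation
\begin{equation}\label{eq:main}
i\partial_t\phi+\frac12\partial_x^2\phi-V(t,x)\phi=0,\qquad x\in\T=\R/2\pi\Z,
\end{equation}
started from low frequency data. By this we mean that in the expansion
\[
\phi(t,x)=\sum_{n\in\Z}u_n(t)e^{inx}
\]
only finitely many $u_n(0)$ are nonzero. They are deterministic, and $\sum|u_n(0)|^2=1$. The potential carries the mass to ever higher frequencies. We ask what one realization of this cascade looks like as $t\to\infty$, with the strength of the potential held fixed.

The potential is a real centered Gaussian field with
\begin{equation}\label{eq:cov}
\E\{V(t,x)V(s,y)\}=\delta(t-s)\sum_{p\ne0}\sigma_pe^{ip(x-y)},\qquad\sigma_p=\sigma_{-p}\ge0,
\end{equation}
and \eqref{eq:main} is understood in the Stratonovich sense, as in the It\^o--Schr\"odinger model of wave propagation \cite{DP}. Our only assumptions are that $\sigma_1>0$ and that finitely many $\sigma_p$ are nonzero. An example is $V=\dot B_1(t)\cos x+\dot B_2(t)\sin x$, with two independent Brownian motions.

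\subsubsection*{The kinetic equation}

By the It\^o formula, the mean intensity $W(t,n)=\E|u_n(t)|^2$ solves
\begin{equation}\label{eq:kin}
\partial_tW(t,n)=\sum_p\sigma_p\big(W(t,n+p)-W(t,n)\big).
\end{equation}
Thus $W$ is the law of a random walk. Its diffusivity and its cumulant generating function are
\[
D=\sum_p\sigma_pp^2,\qquad\Lambda(\la)=\sum_p\sigma_p(e^{\la p}-1).
\]
Equation \eqref{eq:kin} is exact at all times and all frequencies, but it only describes an average.

\subsubsection*{Loose end \#1: the Gaussian law at weak coupling}

For a weak time-dependent potential on $\R^d$, much more is true on the kinetic time scale. Bal, Komorowski and Ryzhik \cite{BKR} proved that the scattered field at a given frequency is asymptotically complex Gaussian, with a variance determined by the kinetic equation. Gu and Ryzhik \cite{GR}, whose paper is our starting point, looked for the boundary between deterministic and random behavior when the data have low frequency. They showed that the original frequencies homogenize, while those created by the potential follow the same Gaussian law. Related results for white in time potentials are in \cite{GS,GK,BN}.

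These theorems involve a small parameter. For a fixed potential, the long time results of \cite{EKS,KS,HKOS} concern averaged quantities. This leaves open whether the Gaussian law holds as $t\to\infty$ at fixed coupling, how far into the high frequencies it extends, and what lies beyond.

\subsubsection*{Loose end \#2: the tails of a diffusion in a random environment}

A hint comes from classical transport. The transition probabilities of an exactly solvable random walk in a space-time random environment have Tracy--Widom fluctuations at distances of order $t$ \cite{BCo}. The KPZ equation was predicted to appear at distances of order $t^{3/4}$ \cite{LDT,BLD}. This was proved for several classes of stochastic flows \cite{DDP,Par}, and for the Kipnis--Marchioro--Presutti model \cite{BCa}. As explained in \cite{BCa}, the intensities of the discrete wave model of \cite{SKR}, which has an independent random scattering matrix at every space-time site, also form a stochastic flow.

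Equation \eqref{eq:main} does not have this structure. The intensities $|u_n|^2$ are not a Markov process, and interference rules out a comparison principle for them. Moreover, all modes are driven by the same finitely many Brownian motions. We have found no KPZ limit theorem for such an equation in the literature.

\subsection*{The end of the Gaussian regime}

Let $G_T(X)=(2\pi T)^{-1/2}e^{-X^2/2T}$, and let $Z$ solve the stochastic heat equation
\begin{equation}\label{eq:she}
\partial_TZ=\frac12\partial_X^2Z+Z\dot{\mathcal W},\qquad Z(0,\cdot)=\delta_0,
\end{equation}
with a space-time white noise $\dot{\mathcal W}$. Then $\log Z$ is the narrow wedge solution of the KPZ equation. Let $\zeta$ be a circular complex Gaussian with $\E|\zeta|^2=1$, independent of $Z$. By symmetry we only discuss positive frequencies. In the first three theorems, $t\to\infty$, $n=n(t)\ge0$, and
\begin{equation}\label{eq:T}
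T=\frac{n^4}{(Dt)^3}.
\end{equation}

\begin{theorem}\label{thm:cross}
If $T\to0$, then $u_n(t)/\sqrt{W(t,n)}\Rightarrow\zeta$. If $T\to T_0\in(0,\infty)$, then
\[
\frac{u_n(t)}{\sqrt{W(t,n)}}\Rightarrow\zeta\,\Big(\frac{Z(T_0,0)}{G_{T_0}(0)}\Big)^{1/2}.
\]
\end{theorem}

The Gaussian law therefore holds at any coupling, and well outside the bulk $n\sim\sqrt t$ of the spectrum. It fails at $n\sim t^{3/4}$. The limit there depends on the medium only through $D$.

\subsection*{The Tracy--Widom regime}

Let $\mathcal A$ be the stationary Airy$_2$ process. Its one-point law is the Tracy--Widom law of the largest eigenvalue of a GUE matrix.

\begin{theorem}\label{thm:TW}
Assume that $T\to\infty$ and $n\le t^{3/4+1/500}$. For $y\in\R$, set $n_y=n+\lfloor(2n^2)^{1/3}y\rfloor$. Then, in the sense of finite-dimensional distributions,
\[
\Big(\frac2T\Big)^{1/3}\Big(\log\frac{|u_{n_y}(t)|^2}{W(t,n_y)}+\frac T{24}\Big)\Rightarrow\mathcal A(y).
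\]
\end{theorem}

This is a single limit, in which $T$ may grow like a power of $t$. The exponent $1/500$ is an artifact of the proof. We expect Tracy--Widom fluctuations, around a corrected centering, for all larger $n=o(t)$, but we do not prove this.

\subsection*{The typical intensity}

The leading term can be identified in a much wider range.

\begin{theorem}\label{thm:lln}
Assume that $T\to\infty$ and $n\le t^{1-\eps}$ for some $\eps>0$. Then
\[
\frac1T\log\frac{|u_n(t)|^2}{W(t,n)}\to-\frac1{24}\quad\hbox{in probability.}
\]
\end{theorem}

Beyond $t^{3/4}$, the solution of the kinetic equation is thus produced by rare realizations. The last result reaches frequencies proportional to $t$, and has no restriction on time.

\begin{theorem}\label{thm:all}
There exist $\la_0,C>0$ such that for all $\la\in(0,\la_0]$ and $t\ge0$, with $T=D\la^4t$,
\[
\E\Big|\log\sum_ne^{\la n}|u_n(t)|^2-t\Lambda(\la)+\frac T{24}\Big|\le C\big(1+\sqrt T+\la^{1/44}T\big).
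\]
\end{theorem}

The kinetic equation gives the growth rate $\Lambda(\la)$ for the same sum. By the Chebyshev inequality, for a small fixed $v>0$ and large $t$, the mass above the frequency $vt$ is exponentially smaller than its mean, with probability at least $1-Cv^{1/44}$.

The theorems also apply on the line with the periodic potential \eqref{eq:cov}, in each Bloch fiber: a quasi-momentum is removed by a Galilean transformation, which preserves the law of $V$. They do not cover the potentials of \cite{GR}, whose correlations decay in space and have a nonzero time scale.

The space-time white noise in \eqref{eq:she} is created by dispersion. The modes $n$ and $n+p$ exchange mass through the temporal frequency $p(n+p/2)$ of the potential, and distinct frequencies of a white noise are independent. To make this precise we use the classical fourth moment equation (see \cite{GS}) as the equation of a Markov jump process, and prove an elliptic estimate for its generator. This gives the covariance of the mass transferred in one mesoscopic time step, for an arbitrary state and with a power saving in the error.

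We then replace the time steps of \eqref{eq:main}, one by one, by steps of \eqref{eq:she}. The errors add up linearly in $T$, although the moments of the intensity grow exponentially. Lindeberg replacement of independent weights was used to prove Tracy--Widom limits for directed polymers in \cite{KQ,Ran}; here there are no such weights to exchange. Theorem~\ref{thm:all} is an analog of the high temperature asymptotics for polymers in \cite{Nak}.

Section~\ref{sec:fourth} contains the one-step estimate, and Section~\ref{sec:gauss} shows that a single mode is Gaussian given the local intensity. In Section~\ref{sec:tilt} we iterate the one-step estimate in the tail of the spectrum. The replacement argument is in Section~\ref{sec:comp}, and the theorems are deduced in Section~\ref{sec:proofs}. The Appendix collects what we need about \eqref{eq:she}.

\section{The fourth moment and the one-step estimate}\label{sec:fourth}

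In the Fourier variables, \eqref{eq:main} is the unitary flow on $\ell^2(\Z)$ given by
\begin{equation}\label{eq:sde}
du=-i\Omega u\,dt-i\sum_pS_pu\circ db_p,\qquad(\Omega u)_n=\frac{n^2}2u_n,\quad(S_pu)_n=u_{n-p}.
\end{equation}
Here $b_p$, $p>0$, are independent complex Brownian motions with $\E|b_p(t)|^2=\sigma_pt$, and $b_{-p}=\bar b_p$. In this section and the next, $u(0)\in\ell^2$ is an arbitrary deterministic vector.

We write $\|\cdot\|_q$ for the norm in $L^q(\mathbb P)$, with a fixed but arbitrary $q\ge2$. Constants depend on $(\sigma_p)$ and on the fixed parameters of a statement, such as $q$. The parameter $\la>0$ is always small, depending on the same quantities.

\subsubsection*{The diffusive scaling}

Set $\tau=1/(D\la^2)$, and define the rescaled intensity and the currents by
\[
m_s=\sum_n|u_n(s\tau)|^2\delta_{\la n},\qquad J_p(s,g)=\sum_ng\big(\la n+\tfrac{\la p}2\big)\bar u_{n+p}(s\tau)u_n(s\tau).
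\]
We write $m(f)=\int f\,dm$, and $P_s$ for the convolution with $G_s$. The It\^o formula gives
\begin{equation}\label{eq:ito}
dm_s(f)=m_s(\mathcal Kf)\,ds+dM_s,\qquad d\langle M\rangle_s=\frac1D\sum_p\sigma_pp^2|J_p(s,\nabla_pf)|^2ds,
\end{equation}
where $M$ is a martingale, and
\[
\mathcal Kf=\tau\sum_p\sigma_p\big(f(\cdot+\la p)-f\big),\qquad\nabla_pf=\frac{f(\cdot+\la p/2)-f(\cdot-\la p/2)}{\la p}.
\]

A \emph{weight} is a function $w>0$ on $\R$ such that $\log w$ is Lipschitz, and its \emph{slope} is the Lipschitz constant. We write $f\prec w$ if $|f^{(i)}|\le w$ for $0\le i\le10$. The operators $P_s$ do not increase the slope. For weights of bounded slope, $P_1w\asymp w$ and $P_1w\prec Cw$. The concentration of a measure will be described by
\[
\I(m,w)=\sum_{i\in\Z}m\big(w1_{[i,i+1)}\big)^2\le m(w)^2 .
\]
Splitting $m$ into unit intervals shows that
\begin{equation}\label{eq:L2}
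\int w^2(P_sm)^2dx\le Cs^{-1/2}\,\I(m,w),\qquad0<s\le2.
\end{equation}

\begin{lemma}\label{lem:mass}
If $w$ has bounded slope and $0<m_0(w)<\infty$, then $\|\sup_{s\le1}(m_s(w)/m_0(w))^{\pm1}\|_q\le C$.
\end{lemma}
{\bf Proof.} Take $f=P_1(w\wedge l)$ in \eqref{eq:ito}. Then $|\mathcal Kf|\le Cf$ and $|J_p(s,\nabla_pf)|\le Cm_s(f)$, uniformly in $l$. Hence $\log m_s(f)$ has bounded drift and bounded quadratic variation. Now let $l\to\infty$.~$\Box$

\subsubsection*{The fourth moment equation}

Let $u(0)$ be finitely supported, with $\|u(0)\|=1$. The ambiguity function
\[
A(t,p,y)=\sum_n\bar u_{n+p}(t)u_n(t)e^{i(n+p/2)y}
\]
satisfies, with $\psi(y)=\sum_l\sigma_l(1-\cos ly)$,
\begin{equation}\label{eq:A}
dA(p,y)=\big(p\partial_y-\psi(y)\big)A(p,y)\,dt+2\sum_l\sin(ly/2)A(p+l,y)\,db_l.
\end{equation}
For $a\in\R$, the function
\[
F_a(t,p,y)=\E\{A(t,p,y+a/2)\bar A(t,p,y-a/2)\}
\]
is $2\pi$-periodic in $y$. We equip $\Z\times\T$ with the counting measure times $dy/2\pi$, and write $[\Phi](p)$ for the mean of $\Phi(p,\cdot)$. By the Cauchy--Schwarz and Plancherel relations,
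\begin{equation}\label{eq:Fbd}
\|F_a\|_{L^\infty}\le1,\qquad\|F_a\|_{L^1}\le1,\qquad[F_a](p)=\E\sum_n|u_n|^2|u_{n+p}|^2e^{i(n+p/2)a}.
\end{equation}
From \eqref{eq:A} we obtain
\begin{equation}\label{eq:F}
\partial_tF_a=\LL F_a-2\sum_l\sigma_l\Big(1-\cos\frac{la}2\Big)\big(F_a(p+l,y)+\cos(ly)F_a(p,y)\big),
\end{equation}
where
\[
\LL\Phi=p\,\partial_y\Phi+\sum_lr_l(y)\big(\Phi(p+l,y)-\Phi(p,y)\big),\qquad r_l(y)=2\sigma_l(1-\cos ly).
\]
This is a Markov generator. Its process is trapped near $(p,y)=(0,0)$, so the next estimate excludes the circle $p=0$.

\begin{lemma}\label{lem:ell}
Let $\Phi\in L^1\cap L^\infty(\Z\times\T)$ be $C^1$ in $y$. For $p,p'\ne0$ and all $y,y'$,
\[
|\Phi(p,y)-\Phi(p',y')|\le C(1+|p-p'|)\,\|\LL\Phi\|_{L^1}.
\]
\end{lemma}
{\bf Proof.} We may take $\Phi$ real. Put $b=\LL\Phi$ and $r=\sum_lr_l$. As $\sigma_1>0$, the ratios $r_l/r$ extend smoothly to $\T$. Replace $\Phi(0,y)$ by the convex combination $\sum_l(r_l/r)\Phi(l,y)$. This makes $b(0,\cdot)$ vanish and adds $(r_p/r)b(0,\cdot)$ to $b(p,\cdot)$, so $\|b\|_{L^1}$ does not increase. For the modified function we prove that
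\begin{equation}\label{eq:semi}
|\Phi|_*:=\sup_p\Big(\osc\Phi(p,\cdot)+\big|[\Phi](p+1)-[\Phi](p)\big|\Big)\le C\|b\|_{L^1},
\end{equation}
which is enough.

Let $e(p)=(|\Phi|_*+\|b\|_{L^1})/(1+|p|)$. Solving the equation for $\partial_y\Phi$ gives $\osc\Phi(p,\cdot)\le Ce(p)$. Next, set $k_l(p)=(l-|p|)_+$ and $\Psi_0=\sum_{l>0}k_l*[r_l\Phi]$. Averaging the equation in $y$ shows that the second difference of $\Psi_0$ is $[b]$. Since $\Psi_0\in\ell^1$, its increments are bounded by $\|b\|_{L^1}$. Also
\[
\Psi_0=k*[\Phi]+O(e),\qquad k=\sum_{l>0}2\sigma_lk_l.
\]
The Fourier series of $k$ is a combination of Fej\'er kernels and is at least $2\sigma_1$. Thus $k$ has an exponentially decaying inverse for the convolution. Applying it to $\Psi_0$, we get a sequence $\Psi$ with
\begin{equation}\label{eq:Psi}
|\Phi(p,y)-\Psi(p)|\le Ce(p),\qquad|\Psi(p+1)-\Psi(p)|\le C\|b\|_{L^1}.
\end{equation}

Suppose that \eqref{eq:semi} fails, and take $\Phi_j$ with $|\Phi_j|_*=1$ and $\|b_j\|_{L^1}\to0$. For $p\ne0$, the derivative $\partial_y\Phi_j(p,\cdot)$ is bounded up to a term that tends to zero in $L^1$. Along a subsequence, $\Phi_j-\Psi_j(0)$ therefore converges uniformly on each circle to a solution of $\LL\Phi_\infty=0$. By \eqref{eq:Psi}, $|\Phi_\infty|\le C/(1+|p|)$, and the supremum in $|\Phi_j|_*$ is attained at a bounded $p$. Hence $\Phi_\infty\ne0$, and we may assume that its maximum is positive.

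The maximum is attained at some $p\ne0$, because $\Phi_\infty(0,y)$ is a convex combination of other values. Choose such a $p$ with the largest modulus. The function $v=\max\Phi_\infty-\Phi_\infty\ge0$ satisfies
\[
p\,\partial_yv(p,y)=rv(p,y)-\sum_lr_lv(p+l,y)\le rv(p,y).
\]
The Gronwall inequality around the circle gives $v(p,\cdot)\equiv0$. Then $r_1v(p\pm1,\cdot)\equiv0$, which contradicts the choice of $p$.~$\Box$

\subsubsection*{The covariance of the currents}

\begin{lemma}\label{lem:cur}
Let $u(0)$ be finitely supported, $\sigma_p\ne0$ and $\theta\le1$. Let $g_s$ and $\tilde g_s$ be real functions, each supported in a fixed interval of length two. Assume that they and their $s$-derivatives are bounded by one in $C^6$. Then
\begin{equation}\label{eq:cur}
\Big|\E\int_0^\theta J_p(s,g_s)\overline{J_p(s,\tilde g_s)}\,ds-\la\int_0^\theta\!\!\int g_s\tilde g_s(P_sm_0)^2dxds\Big|\le C\la^{5/4}\|u(0)\|^4.
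\end{equation}
If $g_s\tilde g_s\equiv0$, then $\la^{5/4}$ can be replaced by $\la^3$.
\end{lemma}
{\bf Proof.} Let $\|u(0)\|=1$. For $\xi,\xi'\in\R$, put $\alpha=\xi-\xi'$, $a=\la\alpha$, $y=\la(\xi+\xi')/2$ and $\beta=1+|\xi|+|\xi'|$. If $\Phi_a=\int_0^\theta F_a(s\tau)ds$, then $\Phi_a(p,y)$ is the first term in \eqref{eq:cur} for the functions $e^{i\xi x}$ and $e^{i\xi'x}$. We claim that, uniformly in $\theta$,
\begin{align}
|\Phi_a(p,y)-\Phi_a(p,0)|&\le C\la^3\beta^3,\label{eq:c1}\\
\Big|\Phi_a(p,y)-\la\int_0^\theta\!\!\int e^{i\alpha x}(P_sm_0)^2dxds\Big|&\le C\la^{5/4}\beta^4.\label{eq:c2}
\end{align}
To get \eqref{eq:cur}, expand $g_s$ and $\tilde g_s$ in Fourier integrals, integrate by parts in $s$, and use \eqref{eq:c2}. If $g_s\tilde g_s\equiv0$, use \eqref{eq:c1} instead. In that case $F_a(s\tau,p,0)$, which depends only on $\xi-\xi'$, contributes zero.

Integrating \eqref{eq:F} in time and using \eqref{eq:Fbd}, we find
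\[
\|\LL\Phi_a\|_{L^1}+\|\LL\Phi_a\|_{L^\infty}\le C(\la^2+a^2).
\]
As $r_l(y)\le Cy^2$, this gives $|\partial_y\Phi_a(p,y)|\le C(\la^2+a^2+y^2)$, and \eqref{eq:c1} follows.

Next, average Lemma~\ref{lem:ell} over $y'$ and over $1\le p'\le1/\la$. Since $\|\Phi_0\|_{L^1}\le1$, we get $\Phi_0(p,\cdot)\le C\la$, and so $|\Phi_a(p,\cdot)|\le C\la$ by Cauchy--Schwarz. Let $\hat m_s(z)=m_s(e^{iz\cdot})=A(s\tau,0,\la z)$. Equation \eqref{eq:A} with $p=0$ now yields, for $s\le1$,
\begin{equation}\label{eq:mhat}
\mathrm{Var}\,\hat m_s(z)\le C\la z^2,\qquad|\E\hat m_s(z)-e^{-sz^2/2}\hat m_0(z)|\le C\la^2z^4.
\end{equation}
Take a smooth even probability density $\chi$ supported in $1\le|x|\le2$, and let $\eta=\la^{1/4}$. The numbers $(\la/\eta)\chi(\la p'/\eta)$ add up to $1+O(\la/\eta)$. Averaging Lemma~\ref{lem:ell} against them and using \eqref{eq:Fbd}, we obtain
\[
\Phi_a(p,y)=\frac\la{2\pi}\int_0^\theta\!\!\int\hat\chi(\eta z)\,\E\Big\{\hat m_s\Big(\frac\alpha2+z\Big)\hat m_s\Big(\frac\alpha2-z\Big)\Big\}dzds+O(\la\eta\beta^2).
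\]
By \eqref{eq:mhat}, replacing $m_s$ by $P_sm_0$ costs at most $C(\la^2\eta^{-3}+\la^3\eta^{-5})\beta^4$. The new product is bounded by $e^{-sz^2}$, so replacing $\hat\chi(\eta z)$ by one costs at most
\[
C\la\int\min(1,\eta^2z^2)z^{-2}dz\le C\la\eta.
\]
What remains is the main term of \eqref{eq:c2}.~$\Box$

\subsubsection*{One time step}

We now express the errors through the local mass. This is needed because the mass in the tail of the spectrum is far smaller than the total.

\begin{proposition}\label{prop:step}
Let $w$ have slope at most $4$, with $m_0(w)<\infty$. Let $f\prec w$ be real, $\theta\le1$, and $M=m_\theta(f)-\E m_\theta(f)$. Then
\begin{align}
\Big|\E M^2-\la\int_0^\theta\!\!\int(P_{\theta-s}f')^2(P_sm_0)^2dxds\Big|&\le C\la^{6/5}\I(m_0,w)+C\la^{5/2}m_0(w)^2,\label{eq:var}\\
\|M\|_q^2&\le C\la\,\I(m_0,w)+C\la^{5/2}m_0(w)^2.\label{eq:mom}
\end{align}
\end{proposition}
{\bf Proof.} By \eqref{eq:ito}, $\E M^2$ is a convex combination, over $p$, of the quantities $\E\int_0^\theta|J_p(s,g_s)|^2ds$ with
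\[
g_s=\nabla_pe^{(\theta-s)\mathcal K}f=P_{\theta-s}f'+O(\la^2w).
\]
Using a partition of unity, write $g_s=C\sum_iw(i)g_s^i$, where $g^i_s$ is supported in $(i-1,i+1)$ and is as in Lemma~\ref{lem:cur}. The numbers $\nu_i=m_0(e^{-5|\cdot-i|})$ satisfy
\begin{equation}\label{eq:nu}
\sum_iw(i)\nu_i\le Cm_0(w),\qquad\sum_iw(i)^2\nu_i^2\le C\I(m_0,w).
\end{equation}
We claim that Lemma~\ref{lem:cur} holds for the pair $g^i,g^j$ with $\|u(0)\|^4$ replaced by $\la^{-1/20}\nu_i\nu_j$. Summing separately over $|i-j|\le1$ and $|i-j|\ge2$ then gives \eqref{eq:var}.

Let $\ell=\frac1{800}\log(1/\la)$. Suppose that two initial states agree on $\{n:|\la n-i|\le\ell\}$, and that both have $\nu_i\le1/\la$. Apply Lemma~\ref{lem:mass} to their difference, with the weight $e^{-a|\cdot-i|}$ and a large constant $a$. It shows that the two currents $J_p(s,g^i_s)$ differ by $O(\la^5)$ in $L^2(\mathbb P)$. The two functions $P_sm_0$ also differ by $O(\la^5)$ on $(i-1,i+1)$.

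If $|i-j|>2\ell$, let $v$ equal $\nu_i^{-1/2}u(0)$ for $|\la n-i|\le\ell$, equal $\nu_j^{-1/2}u(0)$ for $|\la n-j|\le\ell$, and vanish elsewhere. Then $\|v\|^2\le2e^{5\ell}$. By the previous paragraph, $J_p(s,g_s^i)/\nu_i$ and $J_p(s,g_s^j)/\nu_j$ can be replaced by the currents of the solution started from $v$, to which Lemma~\ref{lem:cur} applies. If $|i-j|\le2\ell$, argue in the same way with $v$ equal to $\nu_i^{-1/2}u(0)$ restricted to $|\la n-i|\le3\ell$. Here $\|v\|^2\le e^{15\ell}$ and $e^{-10\ell}\le\nu_i/\nu_j\le e^{10\ell}$. In both cases we lose at most the factor $Ce^{40\ell}=C\la^{-1/20}$, as claimed.

For \eqref{eq:mom}, view $M$ as the terminal value of a continuous martingale with the quadratic variation $\langle M\rangle_s$. By the Markov property, \eqref{eq:var} and \eqref{eq:L2}, the conditional expectation of $\langle M\rangle_\theta-\langle M\rangle_s$ at time $s$ is at most
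\[
Q=C\sup_{s\le1}\big(\la\,\I(m_s,w)+\la^{5/2}m_s(w)^2\big).
\]
As in Garsia's lemma,
\[
\E\langle M\rangle_\theta^q=q\,\E\int_0^\theta\big(\langle M\rangle_\theta-\langle M\rangle_s\big)\,d\langle M\rangle_s^{q-1}\le q\,\E\{Q\langle M\rangle_\theta^{q-1}\},
\]
so $\|\langle M\rangle_\theta\|_q\le q\|Q\|_q$. Lemma~\ref{lem:mass} gives $\|\sup_sm_s([i,i+1))\|_{2q}\le C\nu_i$. By \eqref{eq:nu}, $\|Q\|_q$ is bounded by the right side of \eqref{eq:mom}. The Burkholder inequality completes the proof.~$\Box$

\section{The local Gaussian law}\label{sec:gauss}

After one time step, an individual mode is Gaussian, whatever the initial phases were.

\begin{proposition}\label{prop:gauss}
Let $\la\to0$, and let $n$ and $u(0)$ depend on $\la$ in such a way that
\[
m_0(G_1(\cdot-\la n))=1,\qquad m_0(e^{-3|\cdot-\la n|})\le C.
\]
Then $\la^{-1/2}u_n(\tau)\Rightarrow\zeta$.
\end{proposition}

\subsubsection*{Dissipation of the moments}

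For $j,j'\ge0$, let $\Gamma(t)=\E\{u(t)^{\otimes j}(u(t)^{\otimes j'})^*\}$. This is an operator between symmetric tensor powers of $\ell^2$, and $\|\Gamma\|$ is its Hilbert--Schmidt norm. In the orthonormal basis indexed by the occupation numbers $\eta=(\eta_l)_{l\in\Z}$, split $\Gamma$ into its diagonal and off-diagonal parts, $\Gamma^{\rm d}$ and $\Gamma^{\rm o}$. If $j\ne j'$, then $\Gamma^{\rm d}=0$. We view the diagonal entries as a symmetric function $\gamma$ on $\Z^j$, with the discrete gradient $\nabla\gamma$.

\begin{lemma}\label{lem:diss}
The norm $\|\Gamma(t)\|$ does not increase, and
\[
\|\Gamma(t)\|^2-\|\Gamma(t+2\pi)\|^2\ge c\big(\|\Gamma^{\rm o}(t)\|^2+\|\nabla\gamma(t)\|_{\ell^2}^2\big).
\]
\end{lemma}
{\bf Proof.} For an operator $B$ on $\ell^2$, let $B^{(j)}$ be the sum of its copies acting on the $j$ factors, and put $\dd(B)\Gamma=B^{(j)}\Gamma-\Gamma B^{(j')}$. The map $\dd$ preserves adjoints and commutators, and $\|\dd(B)\|\le(j+j')\|B\|$. By \eqref{eq:sde},
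\[
\dot\Gamma=-i\dd(\Omega)\Gamma-\tfrac12\mathcal B^2\Gamma,\qquad\mathcal B=\Big(\sum_p\sigma_p\dd(S_p)^*\dd(S_p)\Big)^{1/2}.
\]
The left side in the lemma is thus $\int_0^{2\pi}\|\mathcal B\Gamma(t+s)\|^2ds$. Since $\mathcal B$ is bounded, the Duhamel formula shows, as in \cite{Har}, that this is at least $c\int_0^{2\pi}\|\mathcal Be^{-is\dd(\Omega)}\Gamma(t)\|^2ds$.

Let $E_l=e_{l+1}e_l^*$, where $(e_l)$ is the standard basis. We have $e^{is\Omega}S_1e^{-is\Omega}=\sum_le^{i(l+1/2)s}E_l$. By the Parseval identity in $s$, the terms $p=\pm1$ of the last integral add up to $2\pi\sigma_1\mathcal E(\Gamma(t))$, where
\[
\mathcal E(\Gamma)=\sum_l\big(\|\dd(E_l)\Gamma\|^2+\|\dd(E_l^*)\Gamma\|^2\big).
\]
The same identity shows that $\mathcal E(\Gamma)\le C\|\Gamma\|^2$.

The commutator $\dd([E_l,E_l^*])$ multiplies the entry $(\eta,\eta')$ by the integer $(\eta-\eta')_{l+1}-(\eta-\eta')_l$. If $\eta\ne\eta'$, this is nonzero for some $l$. Hence $\|\Gamma^{\rm o}\|^2\le C\mathcal E(\Gamma)$, and then $\mathcal E(\Gamma^{\rm d})\le C\mathcal E(\Gamma)$. Finally, let $\eta^+$ arise from $\eta$ by moving a particle from $l$ to $l+1$. The entry $(\eta^+,\eta)$ of $\dd(E_l)\Gamma^{\rm d}$ equals $\sqrt{\eta_l(\eta_{l+1}+1)}\,(\gamma(\eta)-\gamma(\eta^+))$, so $\|\nabla\gamma\|_{\ell^2}^2\le C\mathcal E(\Gamma^{\rm d})$.~$\Box$

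\medskip
Let $\|u(0)\|\le C$. If $j\ne j'$, the lemma shows that $\|\Gamma(t)\|$ decays exponentially. If $j=j'\ge1$, then $\|\gamma\|_{\ell^1}\le C$, and the Nash inequality on $\Z^j$ bounds the right side of the lemma from below by $c\|\Gamma(t)\|^{2+4/j}$. It follows that
\begin{equation}\label{eq:nash}
\|\Gamma(t)\|^2\le Ct^{-j/2}.
\end{equation}

\subsubsection*{Convergence of the moments}

{\bf Proof of Proposition~\ref{prop:gauss}.} The transition probabilities of \eqref{eq:kin} at time $\tau$ are at most $C\la e^{-4\la|n-l|}$. The part of $u(0)$ carried by $\la|l-n|>\ell$ therefore contributes at most $Ce^{-\ell/2}$ to $\la^{-1/2}u_n(\tau)$ in $L^2(\mathbb P)$. So it suffices to treat data with $\|u(0)\|\le C$ and $m_0(G_1(\cdot-\la n))\to\rho$, and to show that the moments converge to those of $\sqrt\rho\,\zeta$.

The propagator of \eqref{eq:sde} has the same law as its transpose, because transposition reverses the order of the increments and exchanges $b_p$ with $b_{-p}$. Hence, for $0<\theta<1$, $u_n(\tau)$ has the law of
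\[
\sum_lv_l(\theta\tau)\,u_l((1-\theta)\tau),
\]
where $v$ is an independent solution with $v(0)=e_n$. The moment $\E\{u_n(\tau)^j\bar u_n(\tau)^{j'}\}$ is the bilinear Hilbert--Schmidt pairing of the two corresponding operators, $\Gamma_v$ and $\Gamma_u$. It is exponentially small if $j\ne j'$.

Let $j=j'$. By Lemma~\ref{lem:diss} and \eqref{eq:nash}, we can choose $\theta\in[1/3,2/3]$ so that
\[
\|\Gamma_v^{\rm o}\|^2+\|\nabla\gamma_v\|_{\ell^2}^2\le C\la^{j+2}.
\]
The step functions $\la^{-j}\gamma_v(n+\lfloor x_1/\la\rfloor,\dots,n+\lfloor x_j/\la\rfloor)$ are bounded and tight in $L^1(\R^j)$. A translation by $z$ changes them by at most $C(|z|+\la)$ in $L^2$. They are therefore precompact in $L^2$. For distinct $l_i$ we have $\gamma_v=j!\,\E\prod|v_{l_i}|^2$, and by \eqref{eq:mom} the rescaled intensity of $v$ concentrates at $G_\theta(\cdot-\la n)$. This identifies the limits, and we get
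\[
\|\Gamma_v-j!\,\pi^{\otimes j}\|=o(\la^{j/2}),
\]
where $\pi$ is the multiplication by $\la G_\theta(\la l-\la n)$. Since $\|\Gamma_u\|\le C\la^{j/2}$,
\[
\la^{-j}\E|u_n(\tau)|^{2j}=j!\,\E\{m_{1-\theta}(G_\theta(\cdot-\la n))^j\}+o(1)\to j!\,\rho^j,
\]
again by \eqref{eq:mom}.~$\Box$

\section{The tilted intensity}\label{sec:tilt}

We return to the initial data of the Introduction. To follow the tail of the spectrum, define measures $\mu_k$, $k=0,1,\dots$, by
\begin{equation}\label{eq:mu}
\mu_k(f)=e^{-k\tau\Lambda(\la)}\int e^xf(x-k)\,m_k(dx).
\end{equation}
Let $\F_k$ be generated by the potential up to the time $k\tau$, and let $\E_k$ be the corresponding conditional expectation. Put $M_k(f)=\mu_{k+1}(f)-\E_k\mu_{k+1}(f)$. For a weight $w$ of slope at most $3$ and $f\prec w$, we have
\begin{align}
\E_k\big(\mu_{k+1}(w)/\mu_k(w)\big)^{\pm q}&\le C,\label{eq:H0}\\
|\E_k\mu_{k+1}(f)-\mu_k(P_1f)|&\le C\la^2\mu_k(w),\label{eq:H1}\\
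\Big|\E_kM_k(f)^2-\la\int_0^1\!\!\int\big(P_{1-s}(f+f')\big)^2(P_s\mu_k)^2dxds\Big|&\le C\la^{6/5}\I(\mu_k,w)+C\la^{5/2}\mu_k(w)^2,\label{eq:H2}\\
(\E_k|M_k(f)|^q)^{2/q}&\le C\la\,\I(\mu_k,w)+C\la^{5/2}\mu_k(w)^2.\label{eq:H3}
\end{align}
Indeed, \eqref{eq:H0}, \eqref{eq:H2} and \eqref{eq:H3} are Lemma~\ref{lem:mass} and Proposition~\ref{prop:step}, rewritten with the help of
\begin{equation}\label{eq:tiltG}
e^{x-s/2}G_s(x-y)=e^yG_s(x-s-y),\qquad\tau\Lambda(\la)=\tfrac12+O(\la^2).
\end{equation}
As for \eqref{eq:H1}, the mean of $\mu_k$ evolves with the generator $\tau\sum_p\sigma_pe^{\la p}(f(\cdot+\la p)-f)-f'$. By the Taylor formula this is $f''/2+O(\la^2w)$. In particular, \eqref{eq:H1} only requires $|f^{(i)}|\le w$ for $1\le i\le4$.

By \eqref{eq:H2}, the effective noise has strength $\sqrt\la$. It becomes important at distances $\la^{-1}$ and times $\la^{-2}$. We will use two slightly shorter distances, with $R^2$ and $K^2$ integer:
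\begin{equation}\label{eq:scales}
\delta=10^{-3},\qquad R\sim\la^{-1+\delta},\qquad K\sim\la^{-1+3\delta/4}.
\end{equation}
We write $O_P(1)$ for a tight family of random variables, and $o_P(1)$ for one that tends to zero in probability.

\subsubsection*{Smoothing over short times}

\begin{lemma}\label{lem:smooth}
Let $1\le r\le\la^{-1+\delta/2}$ with $r^2$ integer, let $k=k_0+r^2$, and set
\[
\M(x)=r^{-1}\mu_{k_0}(e^{-|\cdot-x|/r}).
\]
If $g\prec e^{-2|\cdot-x|}$, then, with norms conditional on $\F_{k_0}$,
\begin{equation}\label{eq:sm1}
\|\mu_k(g)\|_q\le C\M(x),\qquad\|\mu_k(g)-\mu_{k_0}(P_{r^2}g)\|_q\le C\la^{\delta/5}\M(x).
\end{equation}
If also $\int g=0$, then
\begin{equation}\label{eq:sm2}
\|\mu_k(g)\|_q\le C(\la^{1/2}+r^{-1})\M(x).
\end{equation}
\end{lemma}
{\bf Proof.} We count time from $k_0$. Let $\alpha$ be the least constant such that
\[
\|\mu_i([y,y+1))\|_q\le\alpha(1+i)^{-1/2}r\M(y)\qquad\hbox{for all }i\le r^2,\ y\in\R.
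\]
It is finite by \eqref{eq:H0}. We have $P_jg\prec Cw_j$ with
\[
w_j(y)=(1+j)^{-1/2}\exp\Big(-\frac{3|y-x|}{2\sqrt{1+j}}\Big).
\]
As $\M$ has slope at most $1/r$, for $i,j<r^2$ we get
\[
\|\mu_i(w_j)\|_q\le\frac{C\alpha r\M(x)}{\sqrt{1+i}},\qquad\|\I(\mu_i,w_j)\|_{q/2}\le\frac{C(\alpha r\M(x))^2}{(1+i)\sqrt{1+j}}.
\]
For $1\le l\le r^2$, \eqref{eq:H1} gives
\[
\mu_l(g)-\mu_0(P_lg)=\sum_{i<l}\Big(M_i(P_{l-1-i}g)+O\big(\la^2\mu_i(w_{l-1-i})\big)\Big).
\]
By \eqref{eq:H3} and the Burkholder inequality, the $L^q$ norm of this sum is at most
\begin{equation}\label{eq:duh}
C\alpha r\M(x)\Big\{\Big(\sum_{i<l}\frac\la{(1+i)\sqrt{l-i}}\Big)^{1/2}+\sum_{i<l}\frac{\la^2}{\sqrt{1+i}}\Big\}\le C\la^{\delta/5}\frac{\alpha r\M(x)}{\sqrt{1+l}}.
\end{equation}
Also $|\mu_0(P_lg)|\le Cr\M(x)/\sqrt{1+l}$. Taking $g$ proportional to $G_1(\cdot-x)$ gives $\alpha\le C+C\la^{\delta/5}\alpha$. Thus $\alpha\le C$, and \eqref{eq:sm1} follows.

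If $\int g=0$, then $P_jg\prec C(1+j)^{-1/2}w_j$. For $l=r^2$, the braces in \eqref{eq:duh} are now replaced by
\[
\Big(\sum_{i<l}\frac\la{(1+i)(l-i)^{3/2}}\Big)^{1/2}+\sum_{i<l}\frac{\la^2}{\sqrt{(1+i)(l-i)}}\le\frac{C\la^{1/2}}r,
\]
and $|\mu_0(P_lg)|\le C\M(x)/r$. This is \eqref{eq:sm2}.~$\Box$

\subsubsection*{The overlap}

For a slowly varying weight $H$, define
\[
\iota_k=\frac{\I(\mu_k,H)}{\mu_k(H)^2},\qquad\vartheta_k=\frac1{\mu_k(H)^2}\int_0^2\!\!\int H^2(P_s\mu_k-P_1\mu_k)^2dxds.
\]
By \eqref{eq:L2}, we always have $\vartheta_k\le C\iota_k\le C$.

\begin{lemma}\label{lem:overlap}
If $H$ is deterministic and has slope at most $1/(2R)$, then
\[
\|\iota_k\|_q\le\frac C{\min(R,\sqrt{1+k})}\quad\hbox{for all }k,\qquad\|\vartheta_k\|_q\le\frac{C\la^{1/21}}R\quad\hbox{for }k\ge R^2.
\]
\end{lemma}
{\bf Proof.} For $k\ge1$, apply Lemma~\ref{lem:smooth} with $r=\min(R,\sqrt k)$. We have $\int H\M\le C\mu_{k_0}(H)$ and $H\M\le\mu_{k_0}(H)/r$, so $\int H^2\M^2\le C\mu_{k_0}(H)^2/r$.

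We first prove the bounds with $\mu_{k_0}(H)$ in the denominators. The one for $\iota_k$ follows from \eqref{eq:sm1}. For $\vartheta_k$, use \eqref{eq:L2} when $s\le s_0$. When $s\ge s_0$, use \eqref{eq:sm2} and $G_s-G_1\prec Cs^{-11/2}e^{-2|\cdot|}$. The result is $C(s_0^{1/2}+\la s_0^{-10})/R$, and we take $s_0=\la^{2/21}$.

Next, integrate the second bound in \eqref{eq:sm1}, for $g=G_1(\cdot-x)$, against $H(x)dx$. We see that $\mu_k(P_1H)$ differs from $\mu_{k_0}(P_{r^2+1}H)\asymp\mu_{k_0}(H)$ by $O(\la^{\delta/5})\mu_{k_0}(H)$ in every $L^q$. Thus $\mu_k(H)\ge c\mu_{k_0}(H)$ outside an event whose probability is smaller than any given power of $\la$. On that event we use the trivial bounds.~$\Box$

\subsubsection*{A local lower bound}

Interference could in principle create a deep hole in the spectrum. The next lemma excludes this near a given point.

\begin{lemma}\label{lem:hole}
Fix $A\ge2$. Let $\la\to0$, $\la^{-2}\le N\le\la^{-A}$ and $|x|\le\la N$. Then
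\[
\mu_N(e^{-|\cdot-x|/4K})=O_P(1)\,\mu_N(e^{-|\cdot-x|^2/K^2}).
\]
\end{lemma}
{\bf Proof.} We first show that, for a weight $f$ of slope at most $1/(2R)$,
\begin{equation}\label{eq:heat}
\E|\log\mu_{k+L}(f)-\log\mu_k(P_Lf)|\le C(1+\la L/R).
\end{equation}
Replacing $f$ by $P_1f$ changes the left side by $O(1)$. The difference then becomes the sum of $\log(1+\Delta_i)$ over $k\le i<k+L$, where
\[
1+\Delta_i=\mu_{i+1}(H)/\mu_i(P_1H),\qquad H=P_{k+L-i}f.
\]
By \eqref{eq:H1} and \eqref{eq:H3}, $|\E_i\Delta_i|\le C\la^2$ and $(\E_i\Delta_i^4)^{1/2}\le C(\la\iota_i+\la^2)$. By \eqref{eq:H0}, $(1+\Delta_i)^{-1}$ has bounded conditional moments. The $L^1$ norm of the sum is therefore at most $C(\sqrt S+S)$, where $S=\sum_i(\la\E\iota_i+\la^2)$. Lemma~\ref{lem:overlap} gives $S\le C(\la R+\la L/R)$, and \eqref{eq:heat} follows.

Put $z=|\cdot-x|$ and $\D_k(a)=\log\mu_k(e^{-az})-\log\mu_k(e^{-2az})\ge0$. The Markov inequality gives
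\begin{equation}\label{eq:markov}
\mu_k(z\le d)\ge\tfrac12e^{-\D_k(a)}\mu_k(e^{-az})\qquad\hbox{if }ad\ge1+\D_k(a).
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
a^2L\ge1+\D_k(a)\quad\hbox{implies}\quad\mu_k(P_Le^{-8az})\le C\mu_k(P_Le^{-16az}).
\end{equation}
For $z\le4aL$, both integrands are comparable to $G_L(z)/a$. For $z>4aL$,
\[
P_Le^{-8az}\le e^{-4az+8a^2L}\le e^{-4a^2L}e^{-az}.
\]
By \eqref{eq:markov}, the latter region contributes at most $2e^{-3a^2L}\mu_k(z\le aL)$. This is bounded by a multiple of the contribution of $z\le aL$, which proves \eqref{eq:claim}.

Let $L_j=\lfloor N\la^{j\delta/4}\rfloor$ for $1\le j\le J$, where $J\ge1$ is the first index with $\la L_J\le R$. It is bounded in terms of $A$. Set $L_0=N-L_1-\dots-L_J\sim N$, $k_j=L_0+\dots+L_{j-1}$ and $a_j=8^{j-J-1}/(4K)$. Then
\[
1+\D_0(a_0)\le1+a_0(|x|+1)\ll a_0^2L_0,\qquad a_{j+1}^2L_{j+1}\asymp\la^{-\delta/4}(1+\la L_j/R)\quad(j<J).
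\]
By induction, \eqref{eq:claim} and \eqref{eq:heat} give $\D_{k_{j+1}}(a_{j+1})=O_P(1)(1+\la L_j/R)$ for $j\le J$. For $j=J$ this says that $\D_N(1/4K)$ is tight. Now apply \eqref{eq:markov}.~$\Box$

\section{Comparison with the stochastic heat equation}\label{sec:comp}

Let $Z(S,X;T,Y)$ be the propagator of \eqref{eq:she}, and let $B$ be a two-sided Brownian motion. We take $Z$, $B$ and $V$ independent. The kernel
\[
\mathcal Z(s,x;s',y)=\la Z(\la^2s,\la x;\la^2s',\la y)
\]
is the propagator of the stochastic heat equation with the noise strength $\sqrt\la$. Fix $J$, and take weights $f^1,\dots,f^J$ of slope at most $1/(4R)$ and points $x_1,\dots,x_J$. For $0\le k<N$, define the backward solutions
\[
h_N^j(y)=f^j(y)e^{\sqrt\la(B(y)-B(x_j))},\qquad h_k^j(x)=\int\mathcal Z(k,x;N,y)h_N^j(y)\,dy.
\]
The vector $Y_k\in\R^J$ with the components
\[
Y_k^j=\log\mu_k(P_1h_k^j),\qquad0\le k\le N,
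\]
uses the Schr\"odinger equation for the first $k$ steps and the stochastic heat equation for the others.

\begin{proposition}\label{prop:comp}
Let the derivatives of $\varphi:\R^J\to\R$ of orders one to three be bounded by one. For every $\kappa>0$ and all $N\ge1$,
\[
|\E\varphi(Y_N)-\E\varphi(Y_0)|\le C_\kappa N^\kappa\big(\la^\delta+\la^{1/44}\cdot\la^2N\big).
\]
If all $f^j\equiv1$, this also holds with $\kappa=0$.
\end{proposition}

\subsection*{Regularity of the backward solution}

We use the facts (Z1)--(Z4) listed in the Appendix, and the familiar comparison with stationary solutions (see \cite{CP}). Let $h$ be one of the $h_k^j$. Let $h^\pm$ be the backward solutions, at the same time, with the terminal data $e^{\sqrt\la B(y)\pm y/4R}$. By total positivity, $h/h^+$ decreases and $h/h^-$ increases. By (Z3), there are two-sided Brownian motions $B^\pm$ such that
\begin{equation}\label{eq:sand}
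|\log h(x)-\log h(y)|\le\frac{|x-y|}{4R}+\sqrt\la\sum_\pm|B^\pm(x)-B^\pm(y)|.
\end{equation}
If $f^j\equiv1$, then $\la^{-1/2}\log(h/h(0))$ is itself a Brownian motion, and we take it for both $B^\pm$. Define two weights of slope at most $1/(2R)$:
\[
H(x)=\sup_ye^{-|x-y|/2R}\Big(h(y)+\la^{-1/3}\osc_{[y,y+1]}h\Big),\qquad H_-(x)=\inf_ye^{|x-y|/2R}h(y).
\]
For $s\le2$ and $1\le i\le10$, they satisfy
\begin{equation}\label{eq:env}
cH_-\le P_sh\le CH,\qquad|P_sh-h|+|(P_1h)^{(i)}|\le C\la^{1/3}H.
\end{equation}

\begin{lemma}\label{lem:Xi}
For $k\le N$, the ratio $\Xi=\mu_k(H)/\mu_k(H_-)$ satisfies $\|\Xi\|_q\le C_\kappa N^\kappa$ for every $\kappa>0$. If $f^j\equiv1$, then $\|\Xi\|_q\le C$.
\end{lemma}
{\bf Proof.} For $l\ge1$, let $I_l=[x-lR-1,x+lR+1]$ and
\[
O_l(x)=\sum_\pm\Big(\la^{1/2}\osc_{I_l}B^\pm+\la^{1/6}\max_{[y,y+1]\subset I_l}\osc_{[y,y+1]}B^\pm\Big).
\]
Since $\la R\to0$, Gaussian tail bounds give $\E e^{qO_l}\le Ce^{l/100}$ for each fixed $q$. By \eqref{eq:sand},
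\[
H\le\Theta h,\qquad h\le\Theta H_-,\qquad\Theta(x)=C\sum_{l\ge1}e^{-l/4+O_l(x)}.
\]
Let $\langle\cdot\rangle$ be the average with respect to the probability measure $\pi\mu_k$, where $\pi=h/\mu_k(h)$. The Jensen inequality gives $\Xi\le\langle\Theta\rangle/\langle\Theta^{-1}\rangle\le\langle\Theta\rangle^2$.

We may assume $\kappa<1$. A union bound over unit intervals shows that $\sup_x\Theta(x)(1+|x|)^{-\kappa/2}$ has bounded moments. So does $S=\sup_x(|\log h(x)-\log h(0)|-|x|)$. Moreover,
\[
\langle|x|\rangle\le\log\langle e^{|x|}\rangle\le2S+\log\mu_k(e^{2|x|})-\log\mu_k(e^{-|x|}),
\]
and the right side has $L^q$ norms at most $CN$, by \eqref{eq:H0}. This proves the first claim.

Now let $f^j\equiv1$, and condition on $\mu_k$, which is independent of $h$. Fix $x$ and $l$. Let $\pi^\circ(x)$ be the value of $\pi(x)$ after the increments of $\log h$ inside $I_l$ are erased. It is independent of $O_l(x)$, and $e^{-O_l}\le\pi(x)/\pi^\circ(x)\le e^{O_l}$. Therefore
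\[
\E\{\pi(x)e^{qO_l(x)}\}\le\E\pi^\circ(x)\,\E e^{(q+1)O_l}\le\E\pi(x)\,\E e^{O_l}\,\E e^{(q+1)O_l}.
\]
Integrating against $\mu_k(dx)$ gives $\E\langle e^{qO_l}\rangle\le Ce^{l/50}$, and so $\E\langle\Theta^q\rangle\le C$.~$\Box$

\subsection*{Replacing one step}

{\bf Proof of Proposition~\ref{prop:comp}.} Fix $k<N$, and write $h^j=h^j_{k+1}$, with the envelopes $H^j,H_-^j$. Let $\Xi$, $\iota$ and $\vartheta$ be the maxima over $j$ of the corresponding quantities for $\mu_k$. Lemma~\ref{lem:overlap} applies to $\iota$ and $\vartheta$, because $H^j$ is independent of the potential. Let $\E'$ denote the conditional expectation given $\F_k$, $B$, and the noise of $\mathcal Z$ after the time $k+1$. Set $z_j=\mu_k(P_2h^j)$, and define
\[
e^{Y_{k+1}^j}=z_j(1+\Delta_j),\qquad e^{Y_k^j}=z_j(1+\tilde\Delta_j).
\]
By \eqref{eq:env}, $z_j\ge c\mu_k(H^j)/\Xi$. We claim that
\begin{gather}
|\E'\Delta_j|\le C\Xi\la^{7/3},\qquad(\E'|\Delta_j|^q)^{2/q}\le C\Xi^2(\la\iota+\la^{5/2}),\qquad\E'\log^2(1+\Delta_j)\le C\Xi^2,\label{eq:D1}\\
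\Big|\E'\{\Delta_i\Delta_j\}-\frac\la{z_iz_j}\int h^ih^j(P_1\mu_k)^2dx\Big|\le C\Xi^2\big(\la^{6/5}\iota+\la\sqrt{\iota\vartheta}+\la^{5/2}\big),\label{eq:D2}
\end{gather}
and that the same bounds hold for $\tilde\Delta$.

For $\Delta$, the first bound is \eqref{eq:H1} with $f=P_1h^j$ and $w=C\la^{1/3}H^j$. The second is \eqref{eq:H3} with $w=CH^j$. The third follows from \eqref{eq:H0} for $H^j$ and $H_-^j$. For \eqref{eq:D2}, apply \eqref{eq:H2} to $f=P_1h$ with $h=h^i/z_i\pm h^j/z_j$, and polarize. In the main term, replacing $P_{1-s}(f+f')$ by $h$ costs $C\Xi^2\la^{4/3}\iota$, by \eqref{eq:env} and \eqref{eq:L2}. Replacing $P_s\mu_k$ by $P_1\mu_k$ costs $C\Xi^2\la\sqrt{\iota\vartheta}$, by Cauchy--Schwarz.

For $\tilde\Delta$, let $U(s,y)=\int P_1\mu_k(x)\mathcal Z(k,x;k+s,y)\,dx$. Then $e^{Y_k^j}=\int U(1,y)h^j(y)dy$. In the mild form, with a white noise $\mathcal W'$ independent of the conditioning,
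\[
z_j\tilde\Delta_j=\sqrt\la\int_0^1\!\!\int(P_{1-s}h^j)(y)\,U(s,y)\,\mathcal W'(ds\,dy).
\]
By (Z2), $U(s,y)/P_{1+s}\mu_k(y)=1+O(\la^{1/2})$ in every conditional $L^q$. Hence $\E'\tilde\Delta_j=0$, and the Burkholder and Minkowski inequalities give the second bound in \eqref{eq:D1}. The It\^o isometry, followed by the same two replacements, gives \eqref{eq:D2}. Finally, $1+\tilde\Delta_j$ is an average of the ratios $\mathcal Z(k,x;k+1,y)/G_1(x-y)$, so its positive and negative moments are bounded by (Z2). The claim is proved.

As a function of $\Delta\in(-1,\infty)^J$, the quantity $\varphi\big((\log z_j+\log(1+\Delta_j))_j\big)$ differs from its second order Taylor polynomial at zero by at most
\[
C|\Delta|^3\Big(1+\sum_j|\log(1+\Delta_j)|\Big).
\]
The nonconstant coefficients of this polynomial are bounded, and it is the same for $\Delta$ and $\tilde\Delta$. By \eqref{eq:D1} and \eqref{eq:D2},
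\[
|\E\varphi(Y_{k+1})-\E\varphi(Y_k)|\le C\,\E\big\{\Xi^4\big(\la^{7/3}+\la^{6/5}\iota+\la\sqrt{\iota\vartheta}\big)\big\}.
\]
Now use the H\"older inequality with Lemmas~\ref{lem:overlap} and~\ref{lem:Xi}. For $k\ge R^2$, the right side is at most
\[
CN^\kappa\la^{1+1/42}/R\le CN^\kappa\la^{2+1/44}.
\]
For $k<R^2$ it is at most $CN^\kappa\la/\sqrt{1+k}$, and these terms add up to $CN^\kappa\la R\le CN^\kappa\la^\delta$. Summing over $k$ finishes the proof.~$\Box$

\section{The high frequencies}\label{sec:proofs}

We first prove Theorems~\ref{thm:cross}--\ref{thm:lln}, passing to subsequences when convenient. If $n^2/t$ is bounded, Theorem~\ref{thm:cross} follows from Proposition~\ref{prop:gauss} with $\tau=t$ and the local central limit theorem for \eqref{eq:kin}. We may thus assume that $n^2/t\to\infty$ and $n\le t^{1-\eps}$.

\subsection*{Reduction to the tilted intensity}

Choose
\[
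N=\lfloor n^2/Dt\rfloor,\qquad\la=(N/Dt)^{1/2}.
\]
Then $t=N\tau$, $\la\sim n/Dt$, $T-C\la^2\le\la^2N\le T$, and $N\le\la^{-A}$ for some $A=A(\eps)$. For a frequency $n'$, put $x=\la n'-N$ and $X=\la x$. If $n'=n$, then $0\le x\le1$. If $n'=n_y$ as in Theorem~\ref{thm:TW}, then $X=(2^{1/3}y+o(1))T^{2/3}$. We only consider these two choices.

Since $n'=o(t)$, exponential tilting and the local central limit theorem give
\[
W(t,n')=(1+o(1))(2\pi Dt)^{-1/2}\exp\Big(-\sup_z\big(zn'-t\Lambda(z)\big)\Big).
\]
For $|a|\le1$ we have
\begin{equation}\label{eq:Lam}
\tau\Lambda(\la+\la a)-\tau\Lambda(\la)=a+a^2/2+O(\la^2|a|).
\end{equation}
The supremum thus equals $\la n'-t\Lambda(\la)+x^2/2N+O(\la^2|x|+\la^4N)$, and
\begin{equation}\label{eq:W}
W(t,n')=\la e^{t\Lambda(\la)-\la n'}G_N(x)\,e^{o(1)+O(\la T)}.
\end{equation}

Let $\Pi=\mu_{N-1}(G_1(\cdot-x))$. By \eqref{eq:tiltG},
\[
m_{N-1}(G_1(\cdot-\la n'))=(1+O(\la^2))e^{t\Lambda(\la)-\la n'}\,\Pi.
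\]
We will check in each case that
\begin{equation}\label{eq:tight}
\mu_{N-1}(e^{-2|\cdot-x|})=O_P(1)\,\Pi.
\end{equation}
Then Proposition~\ref{prop:gauss} applies to the last time step, conditionally on $\F_{N-1}$. With \eqref{eq:W}, it gives
\begin{equation}\label{eq:factor}
\frac{u_{n'}(t)}{\sqrt{W(t,n')}}=\zeta_t\Big(\frac\Pi{G_N(x)}\Big)^{1/2}e^{o(1)+O(\la T)},
\end{equation}
where the conditional law of $\zeta_t$ given $\F_{N-1}$ converges in probability to the law of $\zeta$.

If $T\le\la^\delta$, we can use Lemma~\ref{lem:smooth} with $k_0=0$ and $r^2=N-1$. It gives \eqref{eq:tight} and $\Pi/G_N(x)\to1$ in probability. Theorem~\ref{thm:cross} follows in this case.

From now on, $T\ge\la^\delta$. Put $N'=N-1-K^2$ and $T'=\la^2N'$, so that $T-T'=o(\min(1,T))$ and $|X|\le T'$. Lemma~\ref{lem:smooth} with $k_0=N'$ and $r=K$ gives
\begin{equation}\label{eq:last}
\Pi=\mu_{N'}(G_{K^2+1}(\cdot-x))+o_P(1)\M,\qquad\mu_{N-1}(e^{-2|\cdot-x|})=O_P(1)\M,
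\end{equation}
where $\M=K^{-1}\mu_{N'}(e^{-|\cdot-x|/K})$. We will use Proposition~\ref{prop:comp} up to the time $N'$, with $x_1=x_2=x$ and
\[
f^1=\frac1{4K}e^{-|\cdot-x|/2K},\qquad f^2=f^1+G_{K^2}(\cdot-x).
\]
Their slopes are $O(1/K)$, hence smaller than $1/(4R)$. Since $\la K\to0$,
\begin{equation}\label{eq:Bsmall}
\sqrt\la\,|B(y)-B(x)|\le o_P(1)(1+|y-x|/K)\quad\hbox{uniformly in }y.
\end{equation}

At the other end, $Y_0^j=\log h_0^j(0)+o_P(1)$ by \eqref{eq:sand}. By \eqref{eq:Bsmall} and Lemma~\ref{lem:local} of the Appendix, $h_0^j(0)=(1+o_P(1))\la Z(T',X)\int f^j$. As $\int f^j=j$ and $G_N(x)\sim\la G_{T'}(X)$, we arrive at
\begin{equation}\label{eq:Y0}
Y_0^j-\log G_N(x)=\log\frac{Z(T',X)}{G_{T'}(X)}+\log j+o_P(1),\qquad j=1,2.
\end{equation}

\subsection*{The crossover}

{\bf Proof of Theorem~\ref{thm:cross}.} Let $T\to T_0\in[0,\infty)$. Put $\mathcal R=Z(T_0,0)/G_{T_0}(0)$, with $\mathcal R=1$ if $T_0=0$. For a small $\kappa$, the error in Proposition~\ref{prop:comp} tends to zero. Together with \eqref{eq:Y0}, (Z1) and (Z2), this shows that
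\[
\big(e^{Y^1_{N'}},e^{Y^2_{N'}}\big)/G_N(x)\Rightarrow(\mathcal R,2\mathcal R).
\]
By \eqref{eq:Bsmall}, $\M=O_P(1)e^{Y_{N'}^1}$ and
\[
e^{Y^2_{N'}}-e^{Y^1_{N'}}=\mu_{N'}(G_{K^2+1}(\cdot-x))+o_P(1)\M.
\]
Now \eqref{eq:last} gives $\Pi/G_N(x)\Rightarrow\mathcal R$. Since $\mathcal R>0$, it also gives \eqref{eq:tight}. The theorem follows from \eqref{eq:factor}, because $\Pi$ is $\F_{N-1}$-measurable.~$\Box$

\subsection*{Beyond the crossover}

{\bf Proof of Theorems~\ref{thm:TW} and~\ref{thm:lln}.} Let $T\to\infty$. By Lemma~\ref{lem:hole} at the time $N'$ and \eqref{eq:Bsmall}, the ratio of any two of the quantities
\[
\M,\qquad\mu_{N'}(G_{K^2+1}(\cdot-x)),\qquad e^{Y_{N'}^1}
\]
is tight. Thus \eqref{eq:last} gives \eqref{eq:tight}, and \eqref{eq:factor} becomes
\begin{equation}\label{eq:logI}
\log\frac{|u_{n'}(t)|^2}{W(t,n')}=Y_{N'}^1-\log G_N(x)+O_P(1)+O(\la T).
\end{equation}

For Theorem~\ref{thm:lln}, apply Proposition~\ref{prop:comp} to smooth compactly supported functions of $(Y^1-\log G_N(x))/T$. The error is at most $CN^\kappa(\la^\delta+\la^{1/44})$, which tends to zero for a small $\kappa$. By \eqref{eq:Y0} and (Z4), this variable converges to $-1/24$ at $k=0$. It therefore does so at $k=N'$, and \eqref{eq:logI} gives the result.

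For Theorem~\ref{thm:TW}, take $y_1,\dots,y_J$, and use one copy of $f^1$ centered at each of the corresponding points $x$. Apply Proposition~\ref{prop:comp} to smooth compactly supported functions of the $J$ variables
\[
(2/T)^{1/3}\big(Y^1-\log G_N(x)+T/24\big).
\]
The error is at most $CN^\kappa(\la^\delta+\la^{1/44}T^{2/3})$. Here $T\le Ct^{4/500}$ and $\la\le Ct^{-124/500}$. As $124/44>8/3$, the error tends to zero for a small $\kappa$, and so does $\la T$. By \eqref{eq:Y0} and (Z4), the limit at $k=0$ is $(\mathcal A(y_1),\dots,\mathcal A(y_J))$. We conclude by \eqref{eq:logI}.~$\Box$

\subsection*{Arbitrarily long times}

{\bf Proof of Theorem~\ref{thm:all}.} Here $\la$ is given. By Lemma~\ref{lem:mass}, we may assume that $t=N\tau$ with an integer $N\ge1$. Then $T=\la^2N$, and the quantity to be estimated is
\[
\mathcal Q=\E|\log\mu_N(1)+T/24|.
\]
It is finite by \eqref{eq:H0}. Apply Proposition~\ref{prop:comp} with $J=1$, $f^1\equiv1$, $x_1=0$, and with $\varphi(y)$ a fixed multiple of $(1+(y+T/24)^2)^{1/2}$. By \eqref{eq:sand}, $\E|Y_0-\log h_0(0)|\le C$. Also $h_0(0)$ has the law of $Z^0(T,0)$ in (Z3). Hence
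\[
\E|Y_N+T/24|\le C(1+T^{1/3}+\la^{1/44}T).
\]

It remains to remove the Brownian factor from $Y_N$. Let $a=\frac12(1+T)^{-1/2}$ and
\[
S=\sup_x\big(\sqrt\la|B(x)|-a\la|x|\big),
\]
so that $\E S\le C/a$. By the Jensen inequality,
\[
|Y_N-\log\mu_N(1)|\le C+S+a\log\frac{\mu_N(e^{\la|x|})}{\mu_N(1)}.
\]
From \eqref{eq:kin} and \eqref{eq:Lam} we get $\E\mu_N(e^{\la|x|})\le Ce^{CT}$. The right side above thus has expectation at most $C\sqrt{1+T}+\mathcal Q/2$, and the bound on $\mathcal Q$ follows.~$\Box$

\appendix

\section{The stochastic heat equation}

Let $Z(S,X;T,Y)$ be the solution of \eqref{eq:she} at $(T,Y)$, started from $\delta_X$ at the time $S$, so that $Z(T,Y)=Z(0,0;T,Y)$. We use the following known results.

\begin{itemize}
\item[(Z1)] The propagator is continuous and positive, satisfies the Chapman--Kolmogorov identity, and is independent over disjoint time intervals. The law of $Z(S,X;T,Y)/G_{T-S}(Y-X)$ is invariant under translations, reflections in space and time, and shears. It is totally positive: for $X<X'$ and $Y<Y'$,
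\[
Z(S,X;T,Y)Z(S,X';T,Y')\ge Z(S,X;T,Y')Z(S,X';T,Y).
\]
See \cite{AJRS}.

\item[(Z2)] For $T\le1$, $\|Z(T,X)/G_T(X)-1\|_q\le CT^{1/4}$ and $\|G_T(X)/Z(T,X)\|_q\le C$. The first bound comes from the chaos expansion. The second is in \cite{MF} for $T=1$, and extends to smaller $T$ by scaling and the conditional Jensen inequality.

\item[(Z3)] For $\rho\in\R$ and an independent two-sided Brownian motion $B$, let
\[
Z^\rho(T,Y)=\int e^{B(X)+\rho X}Z(0,X;T,Y)\,dX.
\]
Then $Y\mapsto\log Z^\rho(T,Y)-\log Z^\rho(T,0)-\rho Y$ is a two-sided Brownian motion \cite{BG}. Moreover, $\E|\log Z^0(T,0)+T/24|\le C(1+T^{1/3})$ \cite{BQS,BCFV}.

\item[(Z4)] As $T\to\infty$, with $X=2^{1/3}T^{2/3}y$, the process
\[
y\mapsto(2/T)^{1/3}\big(\log(Z(T,X)/G_T(X))+T/24\big)
\]
converges in law to $\mathcal A$, locally uniformly \cite{QS,Vir,Wu}. The one-point limit is due to \cite{ACQ}.
\end{itemize}

We also need a continuity estimate that is uniform in $T$. The scales are those of \eqref{eq:scales}.

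\begin{lemma}\label{lem:local}
Let $\la\to0$, $T\ge\la^\delta/2$ and $|X|\le T$. Uniformly in $z\in\R$,
\[
\log Z(T,X+\la Kz)-\log Z(T,X)\le o_P(1)(1+|z|).
\]
The left side is $o_P(1)$ uniformly for $z$ in a bounded set.
\end{lemma}
{\bf Proof.} Let $\rho=\la^{-5\delta/8}$, so that $\rho\la K\to0$ and $\rho^2T\to\infty$. By the shear invariance, $Z^\rho(T,Y)$ has the law of $e^{\rho Y+\rho^2T/2}Z^0(T,Y+\rho T)$. At $Y=X-1/\rho$, (Z3) gives
\[
\log Z^\rho(T,Y)=\rho^2T/2+\rho Y+O_P(1)\big(1+T+\sqrt{\rho T}\big)\to\infty\quad\hbox{in probability.}
\]
The negative starting points contribute to $Z^\rho(T,Y)$ an amount whose expectation is at most one. Their share is therefore $o_P(1)$ at $Y=X-1/\rho$. By total positivity, this share decreases in $Y$. Comparing the starting point $0$ with the positive ones, we obtain, uniformly in $X-1/\rho\le Y\le Y'$,
\[
\frac{Z(T,Y')}{Z(T,Y)}\le(1+o_P(1))\frac{Z^\rho(T,Y')}{Z^\rho(T,Y)}.
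\]
By reflection, the same holds with $Z^{-\rho}$ for $Y'\le Y\le X+1/\rho$. Take $Y=X$ for the upper bound and $Y'=X$ for the lower bound. In both cases, the result follows from (Z3) and $\rho\la K\to0$.~$\Box$

\end{document}
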